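\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=25truemm]{geometry}
\usepackage{amssymb,stmaryrd,hyperref}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\partial}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Mod}{\mathrm{Mod}}

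\begin{document}

\title[Repulsion and resolution of multi-solitons]{Repulsion and resolution of multi-solitons for the supercritical nonlinear Schr\"odinger equation with and without a delta potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $L^2$-supercritical focusing nonlinear Schr\"odinger equation on the line, with a repulsive Dirac delta potential or with no potential. We show that solitons of different frequencies repel each other. As a consequence, every $H^1$ solution which stays close in $L^\infty$ to a sum of distant, pairwise different solitons resolves into solitons and radiation: the parameters converge, the distances tend to infinity, and the remainder tends to zero uniformly. The velocities may coincide, the radiation may be large, and one soliton may be pinned at a weak potential. We also show that solitons with distinct frequencies and a common velocity never form a pure multi-soliton. This disproves, for all supercritical powers, a conjecture of Martel and Nguyen on logarithmic two-solitons.
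\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the equation
\begin{equation}\label{NLS}\tag{$\delta$NLS}
i\rd_tu+\rd_x^2u+\gamma\delta u+|u|^{p-1}u=0,\qquad (t,x)\in\R\times\R,
\end{equation}
where $p>5$ and $\gamma\le0$. The case $\gamma=0$ is the usual NLS, and our results are new there as well. We regard $\Delta_\gamma:=\rd_x^2+\gamma\delta$ as an operator from $H^1(\R)$ to $H^{-1}(\R)$. The Cauchy problem is locally well-posed in $H^1(\R)$, with conservation of
\[
E_\gamma(u):=\frac12\|\rd_xu\|_{L^2}^2-\frac\gamma2|u(0)|^2-\frac1{p+1}\|u\|_{L^{p+1}}^{p+1},\qquad M(u):=\|u\|_{L^2}^2
\]
(see \cite{FOO08}). For $\omega>\gamma^2/4$, the positive solution of $-\Delta_\gamma Q+\omega Q=Q^p$ is
\[
Q_{\omega,\gamma}(x)=\Big[\frac{(p+1)\omega}2\sech^2\Big(\frac{(p-1)\sqrt\omega}2|x|+\tanh^{-1}\frac\gamma{2\sqrt\omega}\Big)\Big]^{\frac1{p-1}},
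\]
and $\rd_\omega M(Q_{\omega,\gamma})<0$ (see \cite{FuJe08}). Multi-solitons were constructed by C\^ote, Martel, and Merle for $\gamma=0$, and by Gustafson, Inui, and Shimizu for $\gamma<0$.

\begin{theorem*}[\cite{CMM11,GIS23}]
Take finitely many solitons with pairwise distinct velocities. If $\gamma<0$, assume that a soliton of velocity zero has profile $Q_{\omega,\gamma}$ and is centered at the origin. Then some solution of \eqref{NLS} converges to their sum in $H^1$, exponentially fast as $t\to\infty$.
\end{theorem*}

In view of the soliton resolution conjecture, the next problem is to describe all solutions which stay near such a sum. For one soliton and $\gamma=0$, Krieger and Schlag \cite{KrSc06} constructed a stable manifold. Chen and Moutinho \cite{ChMo25} proved asymptotic stability of multi-solitons on a manifold of finite codimension, for $\gamma=0$, $p>13/2$, and small perturbations in a weighted space. See \cite{Per04,RSS03} for higher dimensions. These results on multi-solitons assume distinct velocities. The separation of the solitons is then part of the hypothesis, and their interaction is integrable in time.

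When velocities coincide, the interaction decides the dynamics, and the solitons need not separate. The cubic equation has time-periodic bound states of two arbitrarily distant solitons with different frequencies \cite{ZaSh72}. For non-critical powers, Nguyen \cite{Ngu19} constructed pairs of solitons of the same frequency at logarithmic distance. Martel and Nguyen \cite{MaNg20} found logarithmic pairs with different frequencies for a cubic system. They conjectured that such pairs also exist for the scalar equation whenever $p\ne3$ \cite[Section 5]{MaNg20}.

We show that for $p>5$ solitons of different frequencies always repel each other, and we use this to remove the assumption on the velocities.

\subsection{Main results}

Let $K\ge1$ and $\llbracket1,K\rrbracket:=\{1,\dots,K\}$. We call its elements \emph{sites} and think of them as ordered from left to right. To each site we attach $\omega_j^0>0$ and $v_j^0\in\R$. If $\gamma<0$, one site $j_0$ stands for the origin, and $v_{j_0}^0=0$. We put $\gamma_{j_0}:=\gamma$, and $\gamma_j:=0$ for the other sites. The profile of the site $j$ is $Q_j^0:=Q_{\omega_j^0,\gamma_j}$, except that we also allow $Q_{j_0}^0:=0$. In that case the origin is called \emph{vacant}, and otherwise it carries a \emph{pinned} soliton. We assume the following.
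\begin{itemize}
\item[(A1)] The pairs $(\omega_j^0,v_j^0)$ of the non-vacant sites are pairwise distinct.
\item[(A2)] If there is a pinned soliton, then $|\gamma|\le\gamma_0$, where $\gamma_0=\gamma_0(p,\omega_1^0,\dots,\omega_K^0)>0$ is given by Proposition \ref{P:spec}.
\end{itemize}
For $L>0$ we define
\[
\mathcal M_L:=\Big\{\sum_{j=1}^Ke^{i(\frac12v_j^0x+\theta_j)}Q_j^0(x-x_j):\ \theta_j\in\R,\ x_{j+1}-x_j\ge L,\ x_{j_0}=0\text{ if }\gamma<0\Big\}.
\]
Our main theorem says that an approximate resolution into solitons, with a fixed accuracy, is an exact one.

\begin{theorem}\label{T:main}
Let $p>5$, $\gamma\le0$, and assume \textup{(A1)} and \textup{(A2)}. For every $M_0>0$ there is $\eps>0$ with the following property. Let $u\in C([0,\infty);H^1(\R))$ solve \eqref{NLS}, with $M(u)\le M_0$ and
\begin{equation}\label{tube}
\dist_{L^\infty}(u(t),\mathcal M_{1/\eps})\le\eps\qquad\text{for all }t\ge0.
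\end{equation}
Then there are $C^1$ functions $x_j,v_j,\omega_j,\theta_j$, with $x_{j_0}=v_{j_0}=0$, such that
\[
u(t,x)=\sum_{j\text{ non-vacant}}e^{i(\frac12v_j(t)(x-x_j(t))+\theta_j(t))}Q_{\omega_j(t),\gamma_j}(x-x_j(t))+\eta(t,x)
\]
and the following hold as $t\to\infty$.
\begin{enumerate}
\item $\omega_j(t)$ and $v_j(t)$ converge, and $\dot x_j(t)-v_j(t)\to0$.
\item $x_{j+1}(t)-x_j(t)\to\infty$ for $j\in\llbracket1,K-1\rrbracket$.
\item $\|\eta(t)\|_{L^q}\to0$ for $2<q\le\infty$, and $\int_0^\infty\|\eta(t)\|^2_{H^1(|x-x_j(t)|\le R)}dt<\infty$ for all $j$ and $R$.
\end{enumerate}
\end{theorem}

\begin{remark}
No order or separation of the velocities is assumed, and $\eta$ need not be localized or small in $H^1$. By (2), there are no weakly bound states of distinct solitons, whether periodic in time or not. The bound states of \cite{ZaSh72} show that the theorem is false for $p=3$.
\end{remark}

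The second theorem treats solutions without radiation.

\begin{theorem}\label{T:pure}
Let $p>5$, $\gamma\le0$, $K\ge2$, and assume \textup{(A1)} and \textup{(A2)}. Suppose that $v_1^0=\dots=v_K^0$. Then there is no $H^1$ solution of \eqref{NLS} such that
\[
\lim_{t\to\infty}\dist_{H^1}(u(t),\mathcal M_L)=0\qquad\text{for every }L>0.
\]
\end{theorem}

\begin{remark}
No rate of convergence and no law for the distances is assumed. For $\gamma=0$ and $K=2$, Theorem \ref{T:pure} disproves the conjecture of \cite{MaNg20} for every $p>5$. Together with \cite{CMM11}, it shows that two solitons of different frequencies form a pure two-soliton if and only if their velocities differ. By \cite{Ngu19}, (A1) cannot be dropped here.
\end{remark}

\begin{remark}
Three limitations should be noted. First, \eqref{tube} is a hypothesis. The solitons are unstable, and we describe the solutions which stay close to them, as in \cite{KMM22}, without constructing a center-stable manifold. Second, we do not know whether Theorem \ref{T:main} holds when two solitons share both frequency and velocity. Third, a pinned soliton requires (A2). By scaling, (A2) holds for any given $\gamma<0$ once all frequencies are multiplied by a large factor. If the origin is vacant, $\gamma<0$ is arbitrary.
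\end{remark}

\subsection{Idea of proofs}

Consider two neighbors at distance $d$ with frequencies $\kappa^2<\omega$. Their relative phase rotates, so the leading term of the interaction averages to zero. The tail $e^{-\kappa y}$ of the wider soliton is scattered by the narrower one, and a reflected tail $\fr e^{\kappa y}$ comes back. This produces an averaged force proportional to $-\fr e^{-2\kappa d}$. A correction of this kind was used for a system in \cite{MaNg20}. Our first main point is that $\fr<0$ for all $p>5$ and all ratios of frequencies. The proof uses the operator identities of Chang, Gustafson, Nakanishi, and Tsai \cite{CGNT07} (see also \cite{Mar22}) and a new inequality for a quadratic form on exponentially growing functions.

The second main point is an almost monotone functional. It adds a weighted sum of the momenta of the solitons to a virial functional for the radiation, with weights chosen so that the exchange of momentum between the two cancels. Its derivative controls the radiation near the solitons and the repulsive force at the same time. For the radiation part we use the weights and a nonlinear inequality of Kowalczyk, Martel, and Mu\~noz \cite{KMM22}. As in the work of Cuccagna and Maeda \cite{CuMa24}, the virial estimate is completed by a resolvent estimate.

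\subsection{Construction of the paper}

Section \ref{S2} contains the linear theory, including the sign of $\fr$. In Section \ref{S3} we compute the averaged force, prove an integrated decay estimate, and derive both theorems. Appendix \ref{AppA} deals with the pinned soliton, and Appendix \ref{AppB} with the uniform decay of the radiation. Throughout, $\langle f,g\rangle:=\Re\int f\bar g\,dx$ and $n:=(p-1)/2>2$.

\section{Linearized operator}\label{S2}

\subsection{Spectrum and reflection coefficient}

In this section $Q$ is either $Q_{\omega,\gamma}$ or, when $\gamma<0$, the zero function. We set
\[
L^+:=-\Delta_\gamma+\omega-pQ^{p-1},\quad L^-:=-\Delta_\gamma+\omega-Q^{p-1},\quad
\cL:=\begin{pmatrix}0&L^-\\-L^+&0\end{pmatrix},
\]
where $\cL$ acts on $(f_1,f_2)=(\Re f,\Im f)$ and is then complexified. If $Q\ne0$, the kernel of $\cL$ is spanned by $iQ$ and, when $\gamma=0$, by $Q'$. The generalized kernel is obtained by adding $\rd_\omega Q$ and, when $\gamma=0$, $iyQ$ (see \cite{CGNT07,LCFFKS08}). In terms of $\psi^\pm=\frac12(f_1\pm if_2)$, the equation $\cL f=-i\lambda f$ reads
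\begin{equation}\label{sys}
(-\rd_y^2+\omega\mp\lambda)\psi^\pm=h^\pm,\qquad h^\pm:=Q^{p-1}\big((n+1)\psi^\pm+n\psi^\mp\big)+\gamma\delta\psi^\pm.
\end{equation}
We consider the following property.
\begin{itemize}
\item[(S)] For $\lambda\in\R\setminus\{0\}$, \eqref{sys} has no nontrivial solution with $\rd_y\psi^\pm\in L^2(\R)$.
\end{itemize}
Since $Q$ decays exponentially, (S) says that $\cL$ has no nonzero imaginary eigenvalue and no threshold resonance.

Assume (S). Let $0<\kappa<\sqrt\omega$, $\lambda:=\omega-\kappa^2$, and $\mu:=\sqrt{\omega+\lambda}$. Then $-i\lambda$ is in the resolvent set of $\cL$, so \eqref{sys} has a unique solution of the form
\[
\psi^+=e^{-\kappa y}+\xi^+,\qquad\psi^-=\xi^-,\qquad\xi^\pm\in H^1(\R),
\]
and it is real. We have $\xi^+=\frac1{2\kappa}e^{-\kappa|\cdot|}*h^+$ and $\xi^-=\frac1{2\mu}e^{-\mu|\cdot|}*h^-$, and $|h^\pm|\lesssim e^{-3\sqrt\omega|y|}$ away from the origin. Hence
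\begin{equation}\label{xi}
|\xi^+|\lesssim e^{-\kappa|y|},\qquad|\xi^-|\lesssim e^{-\mu|y|},\qquad\xi^+=\fr e^{\kappa y}+O(e^{3\sqrt\omega y})\quad(y\le0)
\end{equation}
for a real number $\fr=\fr(\omega,\kappa)$, which we call the \emph{reflection coefficient}. The same formulas show that \eqref{xi} can be differentiated in $y\neq0$, and also in $(\omega,\kappa)$ at the cost of powers of $\langle y\rangle$.

\begin{proposition}\label{P:spec}
\begin{enumerate}
\item Let $Q=Q_{\omega,0}$, or $Q=0$ and $\gamma<0$. Then \textup{(S)} holds, and $\fr(\omega,\kappa)<0$ for all $\kappa\in(0,\sqrt\omega)$.
\item Let $0<\kappa<\sqrt\omega$ be given. If $\gamma<0$ and $|\gamma|$ is small, then $Q=Q_{\omega,\gamma}$ satisfies \textup{(S)} and $\fr(\omega,\kappa)<0$.
\end{enumerate}
\end{proposition}

For $Q=0$, (S) is immediate and $\fr=\gamma/(2\kappa-\gamma)<0$. For $Q=Q_{\omega,0}$ and $p>5$, (S) is a theorem of Krieger and Schlag \cite{KrSc06}, who follow an argument of Perelman. Part (2) is proved in Appendix \ref{AppA}. It remains to determine the sign of $\fr$ for $Q=Q_{\omega,0}$.

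\subsection{Sign of the reflection coefficient}

By scaling, let $\omega=1$, so that $\kappa<1<\mu$ and $\kappa^2+\mu^2=2$. We set
\[
U_2:=(n-1)\sech^2(ny),\qquad U_3:=(n-1)(2n-1)\sech^2(ny),
\]
and $L_2:=-\rd_y^2+1+U_2$, $L_3:=-\rd_y^2+1-U_3$. On the real space $X:=(\R e^{-\kappa y}\oplus H^1)\times H^1$ we define
\begin{align*}
q_0(a,b)&:=\int(a'+\kappa a)^2+b'^2+\mu^2b^2\,dy,\\
q(a,b)&:=q_0(a,b)+\frac12\int U_2(a-b)^2-U_3(a+b)^2\,dy.
\end{align*}

\begin{lemma}\label{L:form}
If $(a,b)\in X\setminus\{0\}$ and $a(0)+b(0)=0$, then $q(a,b)>0$.
\end{lemma}

\begin{proof}
We show that $\int U_3(a+b)^2<2q_0(a,b)$. Use $x=|y|$ as the variable on each half-line, and let $z=\kappa$ on the left one and $z=-\kappa$ on the right one. Put $\hat a:=\rd_xa-za$ and $\hat b:=\rd_xb+\mu b$. Then
\begin{gather*}
q_0(a,b)=2\mu\,a(0)^2+\|\hat a\|_{L^2}^2+\|\hat b\|_{L^2}^2,\\
a+b=a(0)h_z(x)+\int_0^x\big(e^{z(x-s)}\hat a(s)+e^{-\mu(x-s)}\hat b(s)\big)ds,\qquad h_z(x):=e^{zx}-e^{-\mu x}.
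\end{gather*}
Let $\mathcal T$ be the map $(\sqrt{2\mu}\,a(0),\hat a,\hat b)\mapsto a+b$, and set
\[
G_z(x,x'):=\int_0^{\min(x,x')}e^{z(x+x'-2s)}ds.
\]
The kernel $\mathcal H$ of $\mathcal T\mathcal T^*$ is nonnegative, and
\[
\mathcal H(y,x')+\mathcal H(y,-x')=\frac1{2\mu}h_z(x)\big(h_\kappa+h_{-\kappa}\big)(x')+G_z(x,x')+G_{-\mu}(x,x').
\]
Since $\kappa+\mu\le2$, we have
\[
h_z(x)\le2e^{-\frac{\mu-\kappa}2x}\sinh\tfrac{(\kappa+\mu)x}2\le2\sinh x,\qquad
\tfrac12(h_\kappa+h_{-\kappa})(x)\le\sinh x+e^{-x}-e^{-\mu x}\le\mu\sinh x.
\]
Moreover $G_z$ is strictly increasing in $z$, and $G_{\pm1}=e^{\pm\max(x,x')}\sinh\min(x,x')$. Therefore
\begin{equation}\label{kernel}
\mathcal H(y,x')+\mathcal H(y,-x')<2\sinh x\sinh x'+G_1+G_{-1}=2G_1(x,x')\qquad(x,x'>0).
\end{equation}

The function $\varphi_1:=\tanh(nx)\cosh^{1/n}(nx)$ is positive for $x>0$ and solves $L_3\varphi_1=0$. We claim that
\[
\varphi_1(x)=\int_0^\infty G_1(x,x')U_3(x')\varphi_1(x')dx'.
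\]
Indeed, the difference of the two sides is a multiple of $\sinh x$. Both sides have the form $Ce^x+O(e^{-3x})$ at infinity, so this multiple is zero.

By \eqref{kernel}, the Schur test with the function $U_3^{1/2}\varphi_1(|y|)$ gives $\|\mathcal T^*U_3^{1/2}f\|^2<2\|f\|_{L^2}^2$ for every $f\ne0$. Taking $f=U_3^{1/2}(a+b)$, when it is nonzero, we obtain $\|f\|_{L^2}^2<\sqrt{2q_0(a,b)}\,\|f\|_{L^2}$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:spec} (1)]
Let $\mathsf S:=\rd_y+\tanh(ny)$. We use the identities
\[
L^-=\mathsf S^*\mathsf S,\qquad L_2=\mathsf S\mathsf S^*,\qquad\mathsf SL^+\mathsf S^*=\mathsf S^*L_3\mathsf S
\]
from \cite[Section 3]{CGNT07}, which can also be checked by expanding both sides. The function $g:=\psi^+-\psi^-$ solves $L^+L^-g=\lambda^2g$. Hence $\zeta_3:=\mathsf S^2g$ and $\zeta_2:=\lambda^{-1}L_3\zeta_3$ satisfy $L_3\zeta_3=\lambda\zeta_2$ and $L_2\zeta_2=\lambda\zeta_3$. This means that
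\[
Z=(a,b):=\tfrac12(\zeta_3+\zeta_2,\ \zeta_3-\zeta_2)
\]
solves the Euler--Lagrange equations of $q$. By \eqref{xi}, $Z$ decays at $+\infty$, and
\[
a=(1+\kappa)^2e^{-\kappa y}+(1-\kappa)^2\fr e^{\kappa y}+O(e^{\mu y}),\qquad b=O(e^{\mu y})\qquad(y\to-\infty).
\]
Thus $Z\in X\setminus(H^1\times H^1)$. Integration by parts shows that $Z$ is $q$-orthogonal to $H^1\times H^1$, and that
\[
q(Z)=-\lim_{y\to-\infty}(a'+\kappa a)a=-2\kappa(1-\kappa^2)^2\fr.
\]
Next, $\varphi_0:=\cosh^{-(n-1)/n}(ny)$ satisfies $L_3\varphi_0=n(2-n)\varphi_0$. Since $p>5$, the vector $Z_0:=(\varphi_0,\varphi_0)$ has $q(Z_0)=2\langle L_3\varphi_0,\varphi_0\rangle<0$. By Lemma \ref{L:form}, $q$ is positive somewhere on the plane spanned by the $q$-orthogonal vectors $Z$ and $Z_0$. Hence $q(Z)>0$, that is, $\fr<0$.
\end{proof}

\subsection{Local estimates}

Fix $0<\kappa_*<\sqrt\omega$ and put $\|f\|_{\rm w}^2:=\int e^{-\kappa_*|y|}|f|^2dy$. Let $\Lambda f$ be the vector of the numbers $\langle if,e\rangle$, where $e$ runs over the above basis of the generalized kernel. For an interval $I$, let $I'$ be the set of its points within distance one of an endpoint.

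\begin{lemma}\label{L:local}
Assume \textup{(S)}. For every $\tau>0$ there are $R\ge1$ and $C_\tau$ such that, for every compact interval $I$ and $f=f_1+if_2\in C(I;H^1)$,
\begin{align}
\int_I\|f\|_{\rm w}^2dt&\le\tau\int_I\int e^{-|y|/R}|\rd_yf|^2dydt+C_\tau\mathcal B,\label{loc1}\\
\Big|\int_I\int Q^{p-1}f_1f_2\,dydt\Big|&\le\tau\int_I\big(\|f\|_{\rm w}^2+\|\rd_yf\|_{\rm w}^2\big)dt+C_\tau\mathcal B,\label{loc2}
\end{align}
where $\mathcal B:=\int_I\big(\|\rd_tf-\cL f\|_{H^{-1}(-R,R)}^2+|\Lambda f|^2\big)dt+\int_{I'}\|f\|_{\rm w}^2dt$.
\end{lemma}

\begin{proof}
Multiply $f$ by a cutoff in time which equals one on $I\setminus I'$, and use Plancherel's theorem in $t$. It is then enough to find $R$ such that, for all $\lambda\in\R$ and $f\in H^1(\R;\mathbb C^2)$,
\begin{align*}
\|f\|_{\rm w}^2&\le\tau\int e^{-|y|/R}|f'|^2+R\|(\cL+i\lambda)f\|_{H^{-1}(-R,R)}^2+R|\Lambda f|^2,\\
\Big|\Re\int Q^{p-1}f_1\bar f_2\Big|&\le\tau\big(\|f\|_{\rm w}^2+\|f'\|_{\rm w}^2\big)+R\|(\cL+i\lambda)f\|_{H^{-1}(-R,R)}^2.
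\end{align*}
Suppose that the first inequality fails for $R=m\to\infty$ and $(\lambda_m,f_m)$, with $\|f_m\|_{\rm w}=1$. Then $f_m$ is bounded in $H^1_{\loc}$ and $|f_m|\lesssim\langle y\rangle^{1/2}e^{|y|/2m}$. A subsequence converges in $\|\cdot\|_{\rm w}$ to some $f\ne0$ with $f'\in L^2$ and $\Lambda f=0$. Since $\lambda_mf_m$ is bounded in $H^{-1}_{\loc}$, we may assume $\lambda_m\to\lambda$, and then $\cL f=-i\lambda f$. By (S), $\lambda=0$, and so $f\in\ker\cL$. As $\rd_\omega M(Q_{\omega,\gamma})\ne0$, the condition $\Lambda f=0$ forces $f=0$, a contradiction.

If the second inequality fails, we normalize $\|f_m\|_{\rm w}^2+\|f_m'\|_{\rm w}^2=1$. In the same way we obtain a solution of \eqref{sys} with $\|\psi^\pm\|_{\rm w}<\infty$ and $\Im\int Q^{p-1}\psi^+\overline{\psi^-}\ne0$. By symmetry let $\lambda\ge0$. Then $\psi^-$ decays exponentially. Multiplying its equation by $\overline{\psi^-}$ and taking imaginary parts, we see that this integral vanishes, again a contradiction.
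\end{proof}

\section{Proofs}\label{S3}

\subsection{Approximate solution}

\subsubsection{Notation}

A site $j\ne j_0$ has parameters $(x_j,\theta_j,\beta_j,\omega_j)$, where $\beta_j=v_j/2$. A pinned soliton has parameters $(\theta_j,\omega_j)$, and a vacant origin has none. We always put $x_{j_0}=\beta_{j_0}=0$. To a vacant origin we assign a fixed frequency $\omega_{j_0}$ larger than all the others and the phase $\theta_{j_0}=\omega_{j_0}t$. Let $\mathbf p$ be the list of all parameters. We assume that $|\omega_j-\omega_j^0|+|\beta_j-\beta_j^0|\lesssim\eps$, where $\beta_j^0=v_j^0/2$, and that $x_{j+1}-x_j\ge1/(2\eps)$. The symbol $o(1)$ denotes quantities which tend to zero uniformly as $\eps\to0$. We write
\[
y_j:=x-x_j,\quad\Theta_j:=\beta_jy_j+\theta_j,\quad\kappa_j:=\sqrt{\omega_j},\quad w_j:=e^{-\kappa_j|y_j|},\quad R_j:=e^{i\Theta_j}Q_j(y_j),
\]
where $Q_j$ is $Q_{\omega_j,\gamma_j}$ or $0$. For a non-vacant site, $Q_j(y_j)=q_jw_j(1+O(w_j^4))$ with $q_j>0$. We fix $\kappa_*:=\frac1{10}\min_j(\omega_j^0)^{1/2}$ and put $\varrho:=\sum_je^{-\kappa_*|y_j|}$.

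For a \emph{gap} $g\in\llbracket1,K-1\rrbracket$ let $d_g:=x_{g+1}-x_g$ and $\nu_g:=\beta_{g+1}-\beta_g$. The gap is \emph{slow} if $v_g^0=v_{g+1}^0$, and \emph{fast} otherwise. A \emph{cluster} is a maximal set of sites joined by slow gaps. By (A1), the frequencies in a cluster are distinct. We write $k\to j$ if $k$ and $j$ are the ends of a slow gap and $\omega_k<\omega_j$. The size of the interaction is measured by
\[
S_g:=\begin{cases}e^{-\min(\kappa_g,\kappa_{g+1})d_g}&(g\text{ slow}),\\e^{-\kappa_*d_g}&(g\text{ fast}),\end{cases}
\qquad S:=\max_gS_g,\qquad\cS^2:=S^2+\sum_{g\text{ slow}}e^{-\alpha d_g}\nu_g^2.
\]
Here $S=0$ if $K=1$, and $\alpha\in(0,\kappa_*]$ will be fixed in Lemma \ref{L:force}. We write $c$ for small positive constants, and $S^{1-}$ for $S^{1-s}$ with $s>0$ arbitrarily small. Note that
\begin{equation}\label{basic}
w_jw_l\le S\quad(j\ne l),\qquad e^{-\kappa_*d_g}\le S^c,\qquad S_g^{1/2}|\nu_g|\le\cS\quad(g\text{ slow}).
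\end{equation}

\subsubsection{Definition and error}

Let $k\to j$, with gap $g$ and $\sigma:=j-k=\pm1$. Let $\xi^\pm$ and $\fr_g$ be given by \eqref{xi} for $Q=Q_j$ and $\kappa=\kappa_k$. We define
\begin{gather*}
\fe_g:=q_kS_ge^{i(\Theta_k(x_j)-\theta_j)},\qquad
\Xi_{kj}:=e^{i\Theta_j}\big(\fe_g\xi^+(\sigma y_j)+\bar\fe_g\xi^-(\sigma y_j)\big),\\
T_{kj}:=e^{i\Theta_j}\fe_ge^{-\kappa_k\sigma y_j}=q_ke^{-\kappa_k\sigma y_k}e^{i\Theta_k+i(\beta_j-\beta_k)y_j}.
\end{gather*}
Thus $T_{kj}$ approximates the tail of $R_k$ near $x_j$, and $\Xi_{kj}$ is the scattered field. We set
\[
W(\mathbf p):=\sum_jR_j+\sum_{k\to j}\Xi_{kj},\qquad\eta_j:=W-R_j,\qquad\Psi_j:=\sum_{k:\,k\to j}(T_{kj}+\Xi_{kj}).
\]
Let $D:=\sum_j\big(2\beta_j\rd_{x_j}+(\omega_j+\beta_j^2)\rd_{\theta_j}\big)$ be the derivative along the free motion. With $F(u):=|u|^{p-1}u$, the error is
\[
\cE_0:=iDW+\Delta_\gamma W+F(W).
\]
For a distribution, the notation $O(C\varrho)$ allows an additional term $O(C)\gamma\delta$. The symbol $\rd_a$ denotes the derivative in a parameter $a$, and $V_j:=F'(R_j)+\gamma_j\delta$.

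\begin{lemma}\label{L:error}
We have
\begin{equation}\label{eta}
w_j|\eta_j|+w_j|\Psi_j|\lesssim S,\qquad w_j^2|\eta_j-\Psi_j|\lesssim S^c\cS,
\end{equation}
with $c$ independent of $\alpha$, and
\begin{equation}\label{E0}
\cE_0=\sum_j\Big(V_j(\eta_j-\Psi_j)+\frac12F''(R_j)(\eta_j,\eta_j)\Big)+\sum_{k\to j}\Xi'_{kj}+O(S^{9/4}\varrho).
\end{equation}
Here $\Xi_{kj}'$ is $i\Xi_{kj}$ with $\fe_g$ replaced by $-(2\kappa_k\nu_g+i\nu_g^2)\fe_g$. Moreover $\cE_0$, $\rd_{x_j}\cE_0$, and $\rd_{\theta_j}\cE_0$ are $O(S^c\cS\varrho)$, and $\rd_a\cE_0=O(S^{1-}\varrho)$ for every $a$.
\end{lemma}

\begin{proof}
The first bound in \eqref{eta} follows from \eqref{basic}. The function $\eta_j-\Psi_j$ consists of three kinds of terms.

First, there is $R_k-T_{kj}$ with $k\to j$. Where $\sigma y_k\ge0$ it is bounded by $|T_{kj}|(|\nu_g||y_j|+w_k^4)$. Elsewhere it is bounded by $|T_{kj}|$, and $w_j\le S$. Hence $w_j^2|R_k-T_{kj}|\lesssim S_g|\nu_g|+S^2$.

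Second, there are the other $R_l$ with $l\ne j$. They satisfy $w_j^2|R_l|\lesssim e^{-\min(2\kappa_j,\kappa_l)|x_j-x_l|}$. This is at most $S^{1+c}$, since either $j\to l$, or $j$ and $l$ are separated by a fast gap or by at least two gaps.

Third, there is $\Xi_{kl}$ with $l\ne j$, and $w_j|\Xi_{kl}|\lesssim S^{1+c}$. This proves \eqref{eta}.

A computation gives $D\fe_g=(i(\omega_k-\omega_j)-2\kappa_k\nu_g-i\nu_g^2)\fe_g$. By \eqref{sys},
\[
(iD+\rd_x^2)R_j=-F(R_j)-\gamma_j\delta R_j,\qquad(iD+\rd_x^2)\Xi_{kj}=-V_j(T_{kj}+\Xi_{kj})+\Xi'_{kj}.
\]
So the remainder in \eqref{E0} is $F(W)-\sum_j\big(F(R_j)+F'(R_j)\eta_j+\frac12F''(R_j)(\eta_j,\eta_j)\big)$. At a given point, let $w_j\ge w_l$ be the two largest weights, and expand $F(W)$ around $R_j$. Since $p>5$, the remainder is bounded by $w_j^2w_l^3+S^3\lesssim S^{5/2}$. It is also bounded by $\varrho^{10}$, which gives \eqref{E0}.

All these estimates are preserved by $\rd_{x_j}$ and $\rd_{\theta_j}$. A derivative in $\beta_j$ or $\omega_j$ may remove a factor $\nu_g$ or put a polynomial in front of an exponential. This gives the last assertion.
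\end{proof}

\subsubsection{Averaged force}

For a slow gap $g$ with ends $k\to j$ we define
\[
\Pi_g:=-4\kappa_k^2q_k^2\fr_gS_g^2,
\]
and we put $\Pi_g:=0$ for fast gaps and for $g=0,K$. Proposition \ref{P:spec} and (A2) give
\begin{equation}\label{Pi}
\Pi_g\ge cS_g^2\qquad(g\text{ slow}).
\end{equation}

\begin{lemma}\label{L:force}
Let $\alpha$ be small. For each parameter $a$ of type $x_j$ or $\theta_j$ there is a function $\mathcal C_a(\mathbf p)$ with $|\mathcal C_a|\lesssim S^c\cS$ and $|\nabla_{\mathbf p}\mathcal C_a|\lesssim S^{1-}$, such that
\begin{align*}
\langle\cE_0,\rd_{x_j}W\rangle&=\tfrac12(\Pi_{j-1}-\Pi_j)+D\mathcal C_{x_j}+O(S^c\cS^2),\\
\langle\cE_0,\rd_{\theta_j}W\rangle&=D\mathcal C_{\theta_j}+O(S^c\cS^2).
\end{align*}
\end{lemma}

\begin{proof}
We call a term negligible if it is $O(S^c\cS^2)$.

\textbf{Step 1.} We have $\rd_a(W-R_j)=O(S\varrho)$. By \eqref{basic} and Lemma \ref{L:error}, up to negligible terms,
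\begin{equation}\label{force}
\langle\cE_0,\rd_aW\rangle=\Big\langle V_j(\eta_j-\Psi_j)+\sum_{k\to l}\Xi'_{kl}+\frac12F''(R_j)(\Psi_j,\Psi_j),\ \rd_aR_j\Big\rangle.
\end{equation}
The right-hand side is a trigonometric polynomial in the phases. The following terms in it are also negligible.
\begin{itemize}
\item Terms with a site outside the cluster of $j$. They are $O(S^3)$.
\item The $\xi^-$ part of $V_j\Xi_{kl}$ for $l\ne j$. It contributes $O(S^{2+c})$, because its decay rate $\mu$ exceeds $(1+c)\kappa_l$.
\item The $\xi^-$ part of $\Xi'_{kl}$ for $l\ne j$, and the $\xi^+$ part of $\Xi'_{jl}$. They contribute $O(S_g|\nu_g|S^{1-})$.
\end{itemize}
Two kinds of remaining terms are independent of the phases: the $\xi^+$ part of $V_j\Xi_{jl}$, and the terms of $F''(R_j)(\Psi_j,\Psi_j)$ proportional to $|\fe_g|^2$. All the others have the form $\Re(fe^{i\vartheta})$, where $f$ does not depend on the phases and $\vartheta$ is one of
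\[
\theta_k-\theta_l\quad(k\ne l\text{ in the cluster}),\qquad\theta_k+\theta_l-2\theta_j\quad(k\to j,\ l\to j).
\]

\textbf{Step 2.} We treat the oscillating terms. By (A1), $\Omega:=D\vartheta$ stays away from zero, and $D\Omega=0$. Let $\mathcal C_a$ be the sum of the functions $\Re(fe^{i\vartheta}/i\Omega)$. The proof of Lemma \ref{L:error} gives $|f|+|\rd_{d_g}f|\lesssim S^c\cS$ and $|\nabla_{\mathbf p}f|\lesssim S^{1-}$.

It remains to bound $Df=2\sum_{g\text{ slow}}\nu_g\rd_{d_g}f$. Each integral contributing to $f$ depends on the relative positions of at most three sites, and decays exponentially in their diameter. Thus we also have $|\rd_{d_g}f|\lesssim e^{-\kappa_*d_g}$. Take $\alpha=2s\kappa_*$ with $s>0$ small. Interpolating the two bounds and using $\cS\ge S$, we get
\[
|\nu_g\rd_{d_g}f|\lesssim|\nu_g|e^{-\alpha d_g/2}(S^c\cS)^{1-s}\le S^{c(1-s)-s}\cS^2.
\]
This is negligible.

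\textbf{Step 3.} We compute the non-oscillating terms. Recall that $\rd_{\theta_j}R_j=iR_j$ and $\rd_{x_j}R_j=-e^{i\Theta_j}Q_j'-i\beta_jR_j$. By reflection symmetry, it suffices to treat gaps whose wider soliton is on the left.

Let $j\to l=j+1$. By \eqref{xi}, we can replace the $\xi^+$ part of $\Xi_{jl}$ in \eqref{force} by $e^{i\Theta_j}q_j\fr_jS_j^2e^{\kappa_jy_j}$. The error is $O(S_j^2d_j|\nu_j|+S^3)$, which is negligible. The resulting term pairs to zero with $iR_j$. If $j\ne j_0$, then $\int Q_j^pe^{\kappa_jy}dy=2\kappa_jq_j$, and the pairing with $-e^{i\Theta_j}Q_j'$ equals
\[
-q_j\fr_jS_j^2\int(Q_j^p)'e^{\kappa_jy}dy=2\kappa_j^2q_j^2\fr_jS_j^2=-\tfrac12\Pi_j.
\]

Let $k=j-1\to j$. Put $f_\pm:=\psi^+\pm\psi^-$ and $\phi:=\arg\fe_k$. Then $T_{kj}+\Xi_{kj}=e^{i\Theta_j}|\fe_k|(f_+\cos\phi+if_-\sin\phi)$. The average over $\phi$ of its contribution to $\frac12F''(R_j)(\Psi_j,\Psi_j)$ is
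\[
\tfrac{p-1}4|\fe_k|^2e^{i\Theta_j}Q_j^{p-2}(pf_+^2+f_-^2).
\]
This pairs to zero with $iR_j$. If $j\neq j_0$, the equations $L^\pm f_\pm=\lambda f_\mp$ show that $(Q_j^{p-1})'(pf_+^2+f_-^2)$ is the derivative of
\[
f_+'^2+f_-'^2-(\omega_j-pQ_j^{p-1})f_+^2-(\omega_j-Q_j^{p-1})f_-^2+2\lambda f_+f_-.
\]
By \eqref{xi}, this function tends to $0$ at $+\infty$ and to $-8\kappa_k^2\fr_k$ at $-\infty$. Hence the pairing with $-e^{i\Theta_j}Q_j'$ equals $-2\kappa_k^2\fr_k|\fe_k|^2=\frac12\Pi_{j-1}$.
\end{proof}

\subsection{Modulation}

Let $u$ satisfy \eqref{tube}. It is bounded in $L^\infty$, so it is bounded in $H^1$ by the conservation laws. The matrix $\langle i\rd_bW,\rd_aW\rangle$ differs by $O(S^{1-})$ from the block diagonal matrix of the separate solitons, which is invertible. By the implicit function theorem, there is a $C^1$ path $\mathbf p(t)$ in the above range such that
\begin{equation}\label{orth}
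u=W(\mathbf p)+r,\qquad\langle ir,\rd_aW\rangle=0\ \text{ for all }a,\qquad\|r\|_{L^\infty}=o(1).
\end{equation}
Put $\Mod:=\dot{\mathbf p}-D\mathbf p$. Then
\begin{equation}\label{req}
i\rd_tr+\Delta_\gamma r+H+\cE=0,\qquad H:=F(W+r)-F(W),\qquad\cE:=\cE_0+i\sum_b\Mod_b\rd_bW.
\end{equation}
We also set $N:=H-F'(W)r$, so that $|N|\lesssim|r|^2$, and
\[
\|r\|_{\loc}^2:=\int\varrho|r|^2dx,\qquad\cD_0:=\cS^2+\|r\|_{\loc}^2+|\gamma||r(0)|^2=o(1).
\]
The mass and momentum of $R_j$ are $M_j:=M(Q_j)$ and $P_j:=\beta_jM_j$. We remove their oscillations by setting
\[
\widetilde M_j:=M_j+2\mathcal C_{\theta_j},\qquad\widetilde P_j:=P_j-2\mathcal C_{x_j},\qquad\widetilde\beta_j:=\widetilde P_j/\widetilde M_j=\beta_j+O(S^c\cS),
\]
with $\widetilde P_{j_0}=\widetilde\beta_{j_0}:=0$.

\begin{lemma}\label{L:mod}
We have $|\Mod|\lesssim S^c\cS+\cD_0$, and thus $\cE=O(o(1)\cD_0^{1/2}\varrho)$. Moreover,
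\begin{align}
\frac d{dt}\widetilde P_j&=\Pi_{j-1}-\Pi_j-2\langle N,\rd_xR_j\rangle+o(1)\cD_0&&(j\ne j_0),\label{dP}\\
\frac d{dt}\widetilde M_j&=-2\langle N,iR_j\rangle+o(1)\cD_0&&(j\text{ non-vacant}).\label{dM}
\end{align}
\end{lemma}

\begin{proof}
We differentiate the orthogonality conditions. The commutator $[D,\rd_a]W$ is a combination of the $\rd_bW$, so it drops out by \eqref{orth}. We obtain
\[
\langle\cE_0,\rd_aW\rangle+\sum_b\Mod_b\langle i\rd_bW,\rd_aW\rangle=-\langle N,\rd_aW\rangle-\langle r,\rd_a\cE_0\rangle+O(|\Mod|\,\|r\|_{\loc}).
\]
With Lemma \ref{L:error}, this gives the bound on $\Mod$. Up to $O(S^{1-}|\Mod|)=o(1)\cD_0$, the sum over $b$ equals $-\frac12\dot P_j$ for $a=x_j$, and $\frac12\dot M_j$ for $a=\theta_j$. For these $a$ we also have $\langle r,\rd_a\cE_0\rangle=o(1)\cD_0$ and $\frac d{dt}\mathcal C_a=D\mathcal C_a+O(S^{1-}|\Mod|)$. Now apply Lemma \ref{L:force}.
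\end{proof}

\subsection{Integrated decay estimate}

For large $A$ let $\zeta(y):=e^{-\langle y\rangle/A}$, and set
\[
z_j:=\zeta(y_j)e^{-i\widetilde\beta_jx}r,\qquad\cD:=\cS^2+\|r\|_{\loc}^2+\sum_j\|\rd_xz_j\|_{L^2}^2.
\]
For $A\ge2/\kappa_*$ we have, with a constant independent of $A$,
\begin{equation}\label{DD}
\cD_0+\int\varrho|\rd_xr|^2dx\lesssim\cD.
\end{equation}

\begin{proposition}[Integrated decay estimate]\label{P:int}
If $A$ is large and then $\eps$ is small, we have $\int_0^\infty\cD(t)dt<\infty$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T:main} assuming Proposition \ref{P:int}]
The function $S$ is Lipschitz and square integrable in time, so $S\to0$. This is (2). By Lemma \ref{L:mod}, $\widetilde M_j$ and $\widetilde P_j$ have integrable derivatives. Since $\mathcal C_a\to0$, both $M_j$ and $P_j$ converge, and hence so do $\omega_j$ and $v_j$. In Appendix \ref{AppB} we deduce from Proposition \ref{P:int} that $\|r(t)\|_{L^\infty}\to0$. Then $\Mod\to0$, which completes (1). Finally, $\eta$ is bounded in $L^2$ and $\|\eta-r\|_{H^1}\lesssim S$. Together with \eqref{DD}, this gives (3).
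\end{proof}

\subsection{Proof of the integrated decay estimate}

From now on $o(1)$ may depend on $A$. In this subsection the constants $C$ and $c$, with or without numerical subscripts, do not.

\subsubsection{Relative velocities}

Let $\widetilde\nu_g:=\widetilde\beta_{g+1}-\widetilde\beta_g$ and $\mathcal K:=-\sum_{g\text{ slow}}e^{-\alpha d_g}\widetilde\nu_g$. By Lemma \ref{L:mod}, both $\dot d_g-2\nu_g$ and $\widetilde\nu_g-\nu_g$ are $o(1)\cD_0^{1/2}$, and $\frac d{dt}\widetilde\nu_g=O(\cD_0)$. Therefore
\begin{equation}\label{dK}
\frac{d\mathcal K}{dt}\ge\alpha\sum_{g\text{ slow}}e^{-\alpha d_g}\nu_g^2-o(1)\cD.
\end{equation}

\subsubsection{Virial functional}

Let $\ell:=\int_0^\infty\zeta^2dy\ge1$. We define
\[
\phi_j:=\int_0^{y_j}\zeta^2dy+\ell\sigma_j,\qquad c_{jl}:=\ell\big(\sgn(l-j)+\sigma_j\big).
\]
If $\gamma<0$ we take $\sigma_j:=\sgn(j-j_0)$, so that $c_{jj_0}=0$. If $\gamma=0$ we choose $\sigma_j\in[-1,1]$ so that $\sum_lc_{jl}M(Q_l^0)=0$. Let $\chi_j$ be a smooth function of $y_j$ which equals $\ell(\pm1+\sigma_j)$ for $\pm y_j\ge1$. Let $\chi\in C_c^\infty(\R)$ equal one near $0$ if $\gamma<0$, and $\chi:=0$ if $\gamma=0$. We set
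\begin{align*}
\mathcal V_j&:=\int\big(\phi_j-\phi_j|_{x=0}\,\chi\big)\Im(\bar r\rd_xr)dx-\widetilde\beta_j\int\phi_j|r|^2dx+(\widetilde\beta_j-\beta_j^0)\int\chi_j|r|^2dx,\\
\mathcal J_j&:=\mathcal V_j+\sum_{l\ne j_0}c_{jl}\big(\widetilde P_l-\beta_j^0\widetilde M_l\big).
\end{align*}

\begin{lemma}\label{L:virial}
For large $A$ and small $\eps$,
\[
\frac{d\mathcal J_j}{dt}\ge\|\rd_xz_j\|_{L^2}^2+\ell(\Pi_{j-1}+\Pi_j)-C\|r\|_{\loc}^2-o(1)\cD.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $G:=\frac1{p+1}(|W+r|^{p+1}-|W|^{p+1})-\Re(F(W)\bar r)$. By translation and gauge invariance,
\[
\rd_xG=\Re(H\rd_x\bar r+N\rd_x\overline W),\qquad0=\Re(H\,\overline{ir}+N\,\overline{iW}).
\]
Hence \eqref{req} gives, for a smooth weight $\phi(t,x)$,
\begin{align}
\frac d{dt}\int\phi|r|^2&=\int\big(\phi_t|r|^2+2\phi_x\Im(\bar rr_x)\big)+2\langle\phi N,iW\rangle-2\langle\cE,i\phi r\rangle,\label{mass}\\
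\frac d{dt}\int\phi\Im(\bar rr_x)&=\int\Big(\phi_t\Im(\bar rr_x)+\phi_x\big(2|r_x|^2+2G-\Re(H\bar r)\big)-\tfrac12\phi_{xxx}|r|^2\Big)\notag\\
&\quad+2\langle\phi N,W_x\rangle-\gamma\phi_x(0)|r(0)|^2-\langle\cE,2\phi r_x+\phi_xr\rangle.\label{mom}
\end{align}
When $\gamma<0$, \eqref{mom} requires $\phi(t,0)=0$, and the $\delta$ part of $\cE$ then pairs to zero with $\phi r_x$. Both identities follow for $H^1$ solutions by mollifying in $x$. The correction by $\chi$ in $\mathcal V_j$ makes the weight vanish at the origin. Since $\phi_j|_{x=0}$ and its time derivative are $o(1)$, this correction contributes $o(1)\cD$.

\textbf{Step 2.} The terms containing the derivative of $\widetilde\beta_j$ add up to $(\frac d{dt}\widetilde\beta_j)\int(\chi_j-\phi_j)|r|^2$. This is $o(1)\cD$, because $\chi_j-\phi_j\in L^1$ and $\|r\|_{L^\infty}=o(1)$. By \eqref{mass} and \eqref{DD}, $(\widetilde\beta_j-\beta_j^0)\frac d{dt}\int\chi_j|r|^2=o(1)\cD$. The terms with $\cE$ are $o(1)\cD$ by Lemma \ref{L:mod}, and the term $-\gamma\rd_x\phi_j(0)|r(0)|^2$ is nonnegative.

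Next, $\rd_t\phi_j=-\dot x_j\zeta^2$. Replacing $\dot x_j$ by $2\widetilde\beta_j$ costs $|\dot x_j-2\widetilde\beta_j|\,\|z_j\|_{L^2}\|\rd_xz_j\|_{L^2}=o(1)\cD$. The quadratic terms then combine to
\[
\int2\zeta^2|r_x-i\widetilde\beta_jr|^2-\tfrac12(\zeta^2)''|r|^2=2\|\rd_xz_j\|_{L^2}^2-\frac1A\int\langle y_j\rangle^{-3}|z_j|^2.
\]
The last term is at most $CA^{-1}(\|\rd_xz_j\|_{L^2}^2+\|r\|_{\loc}^2)$, since
\begin{equation}\label{zpt}
|z_j|^2\lesssim\|r\|_{\loc}^2+\langle y_j\rangle\|\rd_xz_j\|_{L^2}^2.
\end{equation}

\textbf{Step 3.} We have $|2G-\Re(H\bar r)|\lesssim\varrho|r|^2+|r|^{p+1}$. Following \cite{KMM22}, let $B:=\int\zeta^2|r|^{p+1}$, which is comparable to $\int e^{(p-1)|y_j|/A}|z_j|^{p+1}$. Integrating by parts on both half-lines gives
\[
B\lesssim A\int\zeta|r|^p|\rd_xz_j|\le A\|r\|_{L^\infty}^nB^{1/2}\|\rd_xz_j\|_{L^2}.
\]
Hence $B=o(1)\cD$.

\textbf{Step 4.} The only remaining term in $\frac d{dt}\mathcal V_j$ is $2\langle\phi_jN,W_x-i\widetilde\beta_jW\rangle$. We have $|\phi_j-c_{jj}|\le|y_j|$, and $w_l^{1/2}|\phi_j-c_{jl}|=o(1)$ for $l\ne j$. So this term equals
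\[
2\sum_lc_{jl}\langle N,\rd_xR_l-i\beta_j^0R_l\rangle+O(\|r\|_{\loc}^2)+o(1)\cD,
\]
with an implicit constant independent of $A$. The sum cancels the terms with $N$ coming from \eqref{dP} and \eqref{dM}. Finally, $\sum_lc_{jl}(\Pi_{l-1}-\Pi_l)=\ell(\Pi_{j-1}+\Pi_j)$.
\end{proof}

\subsubsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{P:int}]
Let $\mathcal J:=\mathcal K+\sum_j\mathcal J_j$. By \eqref{Pi}, \eqref{dK}, and Lemma \ref{L:virial},
\begin{equation}\label{dJ}
\frac{d\mathcal J}{dt}\ge c_1\cD-C_1\|r\|_{\loc}^2-C_1\sum_{g\text{ fast}}S_g^2.
\end{equation}
Let $\tau>0$, and let $R$ be given by Lemma \ref{L:local} for the operators $\cL_j$ of all the profiles $Q_j^0$. Define $f_j(t,y):=e^{-i(\beta_jy+\theta_j)}r(t,x_j+y)$. By \eqref{orth}, \eqref{req}, and Lemma \ref{L:mod},
\begin{equation}\label{fj}
\|\rd_tf_j-\cL_jf_j\|_{H^{-1}(-R,R)}^2+|\Lambda f_j|^2=o(1)\cD
\end{equation}
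for fixed $R$. Take $A\ge4R$. We have $|\rd_yf_j|\le\zeta^{-1}(|\rd_xz_j|+2A^{-1}|z_j|)$, so \eqref{zpt} gives
\[
\int e^{-|y|/R}|\rd_yf_j|^2dy\le C_2\cD
\]
with $C_2$ independent of $R$ and $A$. By \eqref{loc1}, on any interval $I=[t_1,t_2]$,
\[
\int_I\|r\|_{\loc}^2dt\le(KC_2\tau+o(1))\int_I\cD\,dt+C_\tau\int_{I'}\|r\|_{\loc}^2dt.
\]
We choose $\tau$ with $4KC_1C_2\tau\le c_1$, then $A$, and then $\eps$. Integrating \eqref{dJ}, we arrive at
\begin{equation}\label{final}
\frac{c_1}2\int_I\cD\,dt\le\mathcal J(t_2)-\mathcal J(t_1)+C\int_{I'}\|r\|_{\loc}^2dt+C\sum_{g\text{ fast}}\int_IS_g^2dt.
\end{equation}
The function $\mathcal J$ is bounded because $r$ is bounded in $H^1$. For a fast gap, $|\dot d_g|\ge c$, so $S_g^2$ is integrable in time. Thus the right-hand side is bounded independently of $I$.
\end{proof}

\subsection{Proof of Theorem \ref{T:pure}}

Suppose that such a solution exists. We may assume $v_j^0=0$ for all $j$, by a Galilean transformation if $\gamma=0$. After a time translation the previous subsections apply, and there are no fast gaps. By the hypothesis and the uniqueness of the modulation,
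\[
\omega_j\to\omega_j^0,\qquad\beta_j\to0,\qquad d_g\to\infty,\qquad\|r\|_{H^1}\to0.
\]
We keep $A$ fixed. Every $o(1)$ above now tends to zero as $t\to\infty$. We set $M_j^0:=M(Q_j^0)$ and
\[
Y(t):=\int_t^\infty\cD\,ds,\qquad Y_1(t):=\int_t^{t+1}\cD\,ds.
\]
Note that $Y_1\in L^1(0,\infty)$.

\textbf{Step 1.} We claim that
\begin{equation}\label{byY}
|\widetilde\beta_j|+|\widetilde M_j-M_j^0|+\cS\lesssim Y.
\end{equation}
The first two terms are bounded by integrating \eqref{dP} and \eqref{dM}. It follows that $|\nu_g|\lesssim Y+S^c\cS$ and $\cS\lesssim S+Y$. Then
\[
\Big|\frac d{dt}S_g^2\Big|\lesssim S_g^2\big(|\nu_g|+d_g|\Mod|\big)\lesssim(S+Y)\cD.
\]
So $S^*(t):=\sup_{s\ge t}S(s)$ satisfies $(S^*)^2\lesssim(S^*+Y)Y$, which proves \eqref{byY}.

\textbf{Step 2.} We show that the radiation carries little momentum compared with $Y$. By \eqref{mass} with $\phi=1$ and a Taylor expansion of $N$,
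\[
\frac d{dt}\|r\|_{L^2}^2=2(p-1)\sum_j\int(Q_j^0)^{p-1}\Re f_j\Im f_j\,dy+o(1)\cD.
\]
We integrate over $[t,\infty)$ and use \eqref{loc2}, \eqref{DD}, and \eqref{fj}. For every $\tau>0$ and all large $t$, this gives
\begin{equation}\label{rL2}
\|r(t)\|_{L^2}^2\le\tau Y(t)+C_\tau Y_1(t).
\end{equation}
Since the frequencies are distinct, $\int w_jw_l\,dx\lesssim S$ for $j\ne l$. By \eqref{byY} and conservation of energy,
\[
E_\gamma(W)=\sum_jE_{\gamma_j}(Q_j^0)+O(Y)=E_\gamma(u)+O(Y).
\]
Also $\langle E_\gamma'(W),r\rangle=\langle iDW-\cE_0,r\rangle=-\langle\cE_0,r\rangle=O(Y)$ by \eqref{orth}. Expanding $E_\gamma(W+r)$, we obtain $\|\rd_xr\|_{L^2}^2\lesssim Y+\|r\|_{L^2}^2$. Together with \eqref{rL2},
\[
|\mathcal V_j|\lesssim\|r\|_{L^2}\|r\|_{H^1}\lesssim\sqrt\tau\,Y+C_\tau Y_1.
\]

\textbf{Step 3.} Let $b_l:=\sum_jc_{jl}$, so that $\mathcal J=\mathcal K+\sum_j\mathcal V_j+\sum_lb_l\widetilde P_l$. We have $\mathcal K=o(1)Y$ and $\mathcal J(t)\to0$. Let $t_2\to\infty$ in \eqref{final}, and take $\tau$ small in Step 2. For large $t$ we get
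\[
\sum_lb_l\widetilde P_l\le-\frac{c_1}4Y+CY_1.
\]
By Lemma \ref{L:mod} and \eqref{byY}, $M_l^0\dot x_l=2\widetilde P_l+o(1)Y+O(\cD)$. Hence, for large $t$,
\[
\frac d{dt}\sum_lb_lM_l^0x_l\le C(Y_1+\cD),
\]
and $\sum_lb_lM_l^0x_l$ is bounded from above.

On the other hand, $b_l$ is strictly increasing in $l$. If $\gamma<0$, then $b_{j_0}=0$, and $b_lx_l\to\infty$ for every $l\ne j_0$. If $\gamma=0$, then $\sum_lb_lM_l^0=0$, and
\[
\sum_lb_lM_l^0x_l=\sum_gd_g\sum_{l>g}b_lM_l^0\to\infty,
\]
because each inner sum is positive. In both cases we have a contradiction. \qed

\appendix

\section{The pinned soliton}\label{AppA}

We prove Proposition \ref{P:spec} (2). Fix $\omega$, and write $\cL_\gamma$ for the operator associated with $Q_{\omega,\gamma}$. As $\gamma\to0$, $\cL_\gamma\to\cL_0$ in the norm of operators from $H^1$ to $H^{-1}$. Hence $\xi^\pm$ and $\fr=\frac1{2\kappa}\int e^{-\kappa y}h^+dy$ converge. It only remains to prove (S).

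Suppose that (S) fails along $\gamma_m\to0$, with $\lambda_m>0$ and solutions $\psi_m$. They are bounded, and we normalize $\|\psi_m\|_{L^\infty}=1$. Let $z$ be a square root of $\omega\mp\lambda_m$ with $\Re z\ge0$. If $z$ is imaginary, then $\psi_m^\pm$ decays and both roots are allowed. We have
\begin{equation}\label{volt}
(\rd_y+z)\psi_m^\pm=\int_y^\infty e^{z(y-s)}h_m^\pm ds,\qquad(\rd_y-z)\psi_m^\pm=-\int_{-\infty}^ye^{z(s-y)}h_m^\pm ds.
\end{equation}
Subtracting gives $|z|\,\|\psi_m^\pm\|_{L^\infty}\lesssim1$, so $\lambda_m$ is bounded. It also follows from \eqref{volt} that $\|\psi_m\|_{L^\infty}\le\|\psi_m\|_{L^\infty(-R,R)}+Ce^{-cR}$. Thus a subsequence converges locally uniformly to a nontrivial solution of \eqref{sys} with $\gamma=0$. The limit satisfies \eqref{volt}, so its derivative is in $L^2$. By (S) for $\gamma=0$, we conclude that $\lambda_m\to0$. Hence $\cL_{\gamma_m}$ has a nonzero imaginary eigenvalue which tends to zero.

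Now $0$ is an isolated eigenvalue of $\cL_0$ of algebraic multiplicity four. So, for small $|\gamma|$, $\cL_\gamma$ has exactly four eigenvalues near zero, counted with multiplicity. Two of them correspond to $iQ$ and $\rd_\omega Q$. By \cite[Proposition 2.1]{GIS23}, for $\gamma<0$ the operator $\cL_\gamma$ has a pair of nonzero real eigenvalues with odd eigenfunctions, whereas $\cL_0$ has no such pair. These eigenvalues are bounded, so they tend to zero with $\gamma$, and they are the other two. This leaves no room for the imaginary eigenvalue, a contradiction.

\section{Uniform decay of the radiation}\label{AppB}

We show that $\int_0^\infty\cD\,dt<\infty$ implies $\|r(t)\|_{L^\infty}\to0$. We use the interaction Morawetz identity of \cite{CGT09,PlVe09}. Let $z:=(1-\chi)r$. By \eqref{req} and Lemma \ref{L:mod},
\[
i\rd_tz+\rd_x^2z+F(z)=h,\qquad|h|\lesssim\varrho\big(|r|+|\rd_xr|+\cD^{1/2}\big).
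\]
Thus $\int|h|(|z|+|\rd_xz|)dx\lesssim\cD$ by \eqref{DD}. The functional
\[
\mathcal I:=\iint\sgn(x-x')|z(x')|^2\Im(\bar z\rd_xz)(x)\,dx\,dx'
\]
is bounded, and
\[
\frac{d\mathcal I}{dt}=2\|\rd_x|z|^2\|_{L^2}^2-\frac{2(p-1)}{p+1}\int|z|^{p+3}dx+O(\cD),
\]
where the last constant may depend on $u$. By the Gagliardo--Nirenberg inequality, $\|z\|_{L^\infty}^6\lesssim\|z\|_{L^2}^2\|\rd_x|z|^2\|_{L^2}^2$. Therefore
\[
\int|z|^{p+3}dx\lesssim\|z\|_{L^\infty}^{p-5}\|z\|_{L^2}^4\|\rd_x|z|^2\|_{L^2}^2.
\]
This term is absorbed if $\eps$ is small in terms of $M_0$. It follows that $\int_0^\infty\|z\|_{L^\infty}^6dt<\infty$. Since $\|\chi r\|_{L^\infty}^2\lesssim\cD$, we get $\int_0^\infty\|r\|_{L^\infty}^6dt<\infty$. Finally, $r$ is bounded in $H^1$ and $\rd_tr$ is bounded in $H^{-1}$. So $\|r(t)\|_{L^\infty}$ is uniformly continuous, and it tends to zero.

\end{document}
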